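# Coulombic Bound States and the Instability of Rotating Black Strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the product of a rotating subextremal Kerr black hole with a circle is an unstable solution of the vacuum Einstein equations, however short the circle and however slow the rotation. The linearised equations have infinitely many smooth, exponentially growing modes which are not pure gauge. Equivalently, the massive spin-two equation on Kerr has growing modes for every positive mass. The modes are bound by the Coulomb tail of the gravitational field and amplified at the horizon. Each of them generates an exact vacuum solution which tends to the string in the infinite past, so the instability is also non-linear.

## 1 Introduction

A stable solution of the Einstein equations need not remain stable when a compact dimension is added to spacetime. The basic test case is a black string, the product of a four-dimensional black hole with a circle. The Kerr black hole is now known to be stable in the whole subextremal range [2, 3], and one would like to know whether some choice of circle preserves this property.

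Long circles do not. Gregory and Laflamme found a growing mode of the Schwarzschild string numerically [4]. Hollands, Prabhu and Wald obtained long-wavelength instabilities of black branes from the canonical energy [5, 6]. Collingbourne gave a direct proof for the Schwarzschild string with circle radius larger than $4M$, and named the Kerr string and the non-linear problem as directions for further work [7]. These arguments give no information about short circles, which are the ones relevant to Kaluza-Klein theory.

A second mechanism is expected to operate when the black hole rotates. Momentum along the circle acts as a mass, and a massive field can be trapped in orbit while it extracts energy from the horizon [8, 9, 10]. For gravitational perturbations this leads to the massive spin-two equation on Kerr. Its unstable spectrum has been studied for slow rotation [11], by matched asymptotics for small mass [12] and numerically [13]. Dias and Santos recently separated the equation and used the resulting ordinary differential equations to compute superradiant branches [14]. The closest theorem known to us is due to Shlapentokh-Rothman [15]. It concerns a scalar test field and an open family of masses, and it does not apply to perturbations of the metric.

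In this paper we settle the stability question for every rotating subextremal Kerr string. For all $0<|a|<M$ and every length of the circle, we construct a growing gravitational mode for each sufficiently large azimuthal number (Theorem 9). The same modes destabilise the product of Kerr with any closed Ricci-flat manifold (Corollary 10). For the circle we then prove non-linear instability (Theorem 12).

Our starting point is an idea which Boulton, Schroers and Smedley-Williams applied to magnetic monopoles [1]. In a suitable symmetry channel, an attractive $1/r$ tail produces infinitely many bound states regardless of the core, and the Coulomb eigenfunctions approximate them. Their proof is variational, whereas our operator is neither selfadjoint nor elliptic. We therefore select one Coulomb state in each channel of high angular momentum and replace the Rayleigh-Ritz principle by a rank-one reduction. We choose the state whose spin is aligned with its orbit. It lies below all scalar and vector states of its channel, and this forces it to satisfy the gauge constraints.

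Several other tools are adapted from earlier work. Our horizon estimate uses the red-shift commutation of Dafermos and Rodnianski [16], in a Fredholm setting like those of Vasy [17] and Warnick [18]. The flux argument uses the current of Crnković and Witten [19] and a horizon gauge modelled on [5, 20]. The unique continuation is of the type studied by Mazzeo [21]. The passage to exact solutions follows the method of high-order approximation in [22, 23].

Sect. 2 contains general results on operators with a horizon and a Coulomb tail. In Sect. 3 we apply them to the linearised Einstein equations and show that the bound states grow. Sect. 4 treats the non-linear problem and Sect. 5 discusses the results. A Carleman estimate is proved in the Appendix.

## 2 Coulombic bound states outside a horizon

Fix $0<a<M$; negative $a$ is obtained by a reflection. Put
$$r_\pm=M\pm\sqrt{M^2-a^2},\qquad \Delta=(r-r_+)(r-r_-),$$
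and fix $r_0\in(M,r_+)$. Let $(r,\theta,\varphi)$ be polar coordinates of $y\in\mathbb R^3$, and let $\Sigma=\{r\ge r_0\}$ and $\Sigma_R=\{r_0\le r\le R\}$. Functions take values in a finite-dimensional Hermitian space $V$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Sigma)$, and $\mathscr S$ for the restrictions of Schwartz functions to $\Sigma$. The area element of the unit sphere is $d\sigma$. The operator
$$\mathcal D=\partial_r\Delta\partial_r+2a\,\partial_r\partial_\varphi+\Delta_{S^2}$$
is elliptic for $r>2M$, but not on all of $\Sigma$.

**Assumption 1.** For some $\mu\ge0$,
$$P(\omega)=-r^{-2}\mathcal D+\mu^2-\omega^2-\frac{2M\omega^2}{r}+B(\omega),\qquad B=r^{-2}\Big(b^0+\sum_i b^i\partial_{y^i}\Big).\tag{1}$$
The matrices $b^0,\dots,b^3$ are polynomials in $\omega$ whose coefficients are smooth on $\Sigma$ and bounded with all their derivatives.

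For $0\le\tau\le1$, let $P_\tau$ be the operator with $B$ replaced by $\tau B$.

**Lemma 2.** *Let $\omega$ range over a compact set. There is $k_0\ge2$ such that, for $k\ge k_0$, $4M\le R\le\infty$ and $u\in\mathscr S$,*
$$\|u\|_{H^{k+1}(\Sigma_R)}\le C_{k,R}\big(\|P_\tau u\|_{H^k(\Sigma_{2R})}+\|u\|_{L^2(\Sigma_{2R})}\big).\tag{2}$$

*Proof.* The operator is uniformly elliptic for $r\ge5M/2$. By a cut-off and interior elliptic estimates, we may assume that $u$ is supported in $r<4M$. With $w=\partial_r^ku$ and a prime for $\partial_r$,
$$\partial_r^k\mathcal Du-k(k+1)w=\Delta w''+(k+1)\Delta'w'+2a\,\partial_\varphi w'+\Delta_{S^2}w.$$
Multiply by $r\bar w'$, integrate against $dr\,d\sigma$ and take the real part. The term with $\partial_\varphi$ drops out. The two boundary terms are non-negative because $\Delta(r_0)<0$. The result is therefore at least
$$\int\Big[\big((k+\tfrac12)r\Delta'-\tfrac12\Delta\big)|w'|^2+\tfrac12|\nabla_{S^2}w|^2\Big]dr\,d\sigma.\tag{3}$$

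By (1), $\partial_r^k\mathcal Du$ is the sum of $-\partial_r^k(r^2P_\tau u)$, derivatives of $u$ of order at most $k$, and a term bounded by $C_0(|w'|+|\nabla_{S^2}w|)$. The constant $C_0$ does not depend on $k$. Since $\Delta'\ge2(r_0-M)>0$, (3) absorbs this last term when $k$ is large. Hence
$$\|w'\|+\|\nabla_{S^2}w\|\le C_k(\|P_\tau u\|_{H^k}+\|u\|_{H^k}).$$

Now solve the equation for $\Delta_{S^2}u$ and apply $\partial_r^j$. Ellipticity on the sphere bounds $\partial_r^ju$ in $L^2(dr;H^{k+1-j}(S^2))$ by the corresponding norms for $j+1$ and $j+2$, together with the right-hand side above. Downward induction from $j=k-1$ bounds $\|u\|_{H^{k+1}}$. Finally, interpolation replaces $\|u\|_{H^k}$ by $\|u\|$. ∎

Let $\mathcal X_k\subset H^{k+1}(\Sigma)$ be the completion of $\mathscr S$ in the norm $\|u\|_{H^{k+1}}+\|r^{-2}\mathcal Du\|_{H^k}$.

**Lemma 3.** *If $\mu^2-\omega^2\notin(-\infty,0]$ and $k\ge k_0$, then $P(\omega):\mathcal X_k\to H^k$ is Fredholm of index zero. If $u\in\mathcal X_k$ and $P(\omega)u\in\mathscr S$, then $u\in\mathscr S$.*

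*Proof.* Put $\lambda=\mu^2-\omega^2$. On $r\ge R$, the operator $P_\tau$ differs from $-\Delta_{\mathbb R^3}+\lambda$ by a second-order operator with coefficients $O(1/R)$. For large $R$ this gives
$$\|v\|_{H^2}\le C\|P_\tau v\|\quad\text{if } \operatorname{supp}v\subset\{r\ge R\}.\tag{4}$$
Together with (2), we obtain
$$\|u\|_{\mathcal X_k}\le C\big(\|P_\tau u\|_{H^k}+\|u\|_{H^1(\Sigma_{2R})}\big).\tag{5}$$
The last term is compact. So $P_\tau$ has closed range and finite-dimensional kernel, and its index is independent of $\tau$ [24, Ch. IV, §5].

On a multiple $w(r)Y_{lj}$ of a spherical harmonic,
$$r^2P_0w=-(\Delta w')'-2iajw'+\big(l(l+1)+\lambda r^2-2M\omega^2r\big)w.$$
The only singular point in $[r_0,\infty)$ is $r_+$. It is regular, with exponents $0$ and $-2iaj/(r_+-r_-)$. Thus the $C^1$ solutions of $P_0w=0$ are the multiples of one analytic solution $w_0$. The Frobenius method also gives a smooth solution of $P_0w=f$ whenever $f$ is smooth, has bounded support and is analytic near $r_+$. Such $f$ are dense in $H^k$.

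At infinity, the homogeneous solutions behave like powers of $r$ times $e^{\pm\sqrt\lambda r}$. If $w_0$ grows, a multiple of it cancels the growing part of $w$, and $P_0$ is bijective on this harmonic. If $w_0$ decays, it spans the kernel, and decay of $w$ imposes one linear condition on $f$. This condition is non-trivial, as one sees by applying $P_0$ to a growing solution cut off near $r_+$. In both cases the index is zero. On the span of all harmonics of sufficiently high degree, the last term in (5) can be absorbed, so $P_0$ is bijective there. This proves the first claim.

As $k$ increases, the kernel can only shrink and the annihilator of the range can only grow. Since the index is zero, neither changes. Hence $Pu\in\mathscr S$ implies $u\in H^k$ for every $k$. For rapid decay, apply (4) to $r^N(1+\epsilon r)^{-N}u$, cut off to a region so distant that the commutator with the weight is absorbed. Then let $\epsilon\to0$ and use elliptic regularity. ∎

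We now introduce the symmetry channels. Suppose that $\mu>0$ and that $P$ commutes with $\partial_\varphi+iS$, where $S$ is a Hermitian matrix with integer eigenvalues. Suppose also that the largest eigenvalue $s$ of $S$ is simple, with unit eigenvector $e$. The *channel* $m$ consists of the functions with $(\partial_\varphi+iS)u=imu$, and $\mathscr S_m$ is its intersection with $\mathscr S$. Lemma 3 holds in each channel, with the same proof. Put
$$\ell=m-s,\qquad n=\ell+1,\qquad\alpha=M\mu^2,\qquad\delta=\alpha^2n^{-3}.$$
From now on $m$ is large, and constants are independent of it. Only harmonics of degree at least $\ell$ occur in the channel. On every spherical shell we therefore have
$$\ell\,\|u/r\|\le\|\nabla u\|.\tag{6}$$

The comparison operator is the shifted Coulomb Hamiltonian
$$H_C=-\Delta_{\mathbb R^3}-\frac{2\alpha}r+\frac{\alpha^2}{n^2}$$
on $L^2(\mathbb R^3)$. By the explicit hydrogen spectrum, it is non-negative in the channel, with kernel spanned by the unit vector
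$$\psi_0=c_n(y^1+iy^2)^\ell e^{-\alpha r/n}\,e.$$
On the orthogonal complement,
$$H_C\ge\alpha^2\big(n^{-2}-(n+1)^{-2}\big)\ge\delta.\tag{7}$$

The radial density of $\psi_0$ is proportional to $r^{2n}e^{-2\alpha r/n}$, so $\|r^{-p}\psi_0\|=O(n^{-2p})$ for each fixed $p$. Multiply $\psi_0$ by a smooth function of $r/n$ which vanishes for $r\le n$ and equals $1$ for $r\ge2n$, and normalise. The result $\psi$ satisfies $\|\psi-\psi_0\|_{H^2}=O(n^{-\infty})$, meaning $O(n^{-N})$ for every $N$. Define
$$\Pi v=\delta\langle v,\psi\rangle\psi,\qquad Q(v)=\langle(H_C+\Pi)v,v\rangle.$$

We consider the frequencies near $\mu$ given by $\omega^2=\mu^2-\alpha^2n^{-2}-\eta$, with $\eta\in\mathbb C$ and $|\eta|\le\delta/4$. Then $P=H_C+\eta+E$, where
$$E=r^{-2}\partial_r(2Mr-a^2)\partial_r-2ar^{-2}\partial_r\partial_\varphi+\frac{2M(\mu^2-\omega^2)}{r}+B.\tag{8}$$

**Lemma 4.** *There is $R\ge4M$ such that, for large $m$ and all $v\in\mathscr S_m$ vanishing on $\Sigma_R$,*
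$$\tfrac34\delta\|v\|^2\le Q(v),\qquad\int_{r\le n^{3/2}}|\nabla v|^2\le3Q(v),\qquad Q(v)\le2\operatorname{Re}\langle(P+\Pi)v,v\rangle.\tag{9}$$

*Proof.* The first inequality follows from (7). By (6),
$$2\alpha\|r^{-1/2}v\|^2\le\tfrac12\|\nabla v\|^2+2\alpha^2\ell^{-2}\|v\|^2.$$
Consequently $\|\nabla v\|^2\le CnQ(v)$ and $\|v/r\|^2\le Cn^{-1}Q(v)$.

Choose radial functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le C/r$, where $\chi_1=1$ for $r\le n^{3/2}$ and $\chi_1=0$ for $r\ge2n^{3/2}$. The localisation formula gives
$$\sum_i\langle H_C\chi_iv,\chi_iv\rangle\le\langle H_Cv,v\rangle+C\|v/r\|^2\le(1+C/n)Q(v).$$
The term $i=2$ is non-negative. On the support of $\chi_1$ we have $2\alpha/r\le\ell^2/2r^2$, so the term $i=1$ is at least $\frac12\|\nabla(\chi_1v)\|^2$. This proves the second inequality.

Integrating by parts in (8) and using these bounds, we find
$$|\langle Ev,v\rangle|\le C\int\Big(\frac{|\nabla v|^2}r+(r^{-2}+n^{-4})|v|^2\Big)\le C(R^{-1}+n^{-1/2})Q(v),$$
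with $C$ independent of $R$. Since $|\eta|\|v\|^2\le Q(v)/3$, the third inequality holds for large $R$ and $n$. ∎

**Theorem 5.** *For every sufficiently large $m$ there are $\omega_m\in\mathbb C$ and $u\in\mathscr S_m$ with $P(\omega_m)u=0$ and*
$$\omega_m=\mu-\frac{M^2\mu^3}{2n^2}+O(n^{-4}),\qquad\|u-\psi\|_{H^1}\to0,\qquad\|u\|_{H^k(\Sigma_R)}=O(n^{-\infty})\tag{10}$$
*for all fixed $k$ and finite $R$. No non-zero solution of $P(\omega_m)v=0$ in $\mathscr S_m$ is orthogonal to $\psi$.*

*Proof.* Take $R$ from Lemma 4 and a radial cut-off $\chi$ which vanishes for $r\le R$ and equals $1$ for $r\ge2R$. For $u\in\mathscr S_m$ put
$$f=(P+\Pi)u,\qquad X=\|u\|_{H^{k_0+1}(\Sigma_{2R})},\qquad Y=Q(\chi u)^{1/2}.$$
Since $\psi$ vanishes on $\Sigma_{4R}$, the estimates (2), (6) and (9) give
$$X\le C\|f\|_{H^{k_0}(\Sigma_{4R})}+Cn^{-1}(X+Y).$$
Pairing $(P+\Pi)\chi u=\chi f+[P,\chi]u$ with $\chi u$, and using (6) and (9) again, gives
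$$Y\le C\delta^{-1/2}\|f\|+Cn^{-1}X.$$
For large $n$ we conclude that
$$\|u\|\le C\big(\delta^{-1}\|f\|+\delta^{-1/2}\|f\|_{H^{k_0}(\Sigma_{4R})}\big).\tag{11}$$
This extends by density to the channel in $\mathcal X_{k_0}$. By Lemma 3, $P+\Pi$ is invertible there, and its inverse is holomorphic in $\eta$. The last claim of the theorem follows.

We have $\partial_r\psi_0=(\ell/r-\alpha/n)\psi_0$, and an angular derivative of $\psi_0$ costs a factor $O(n)$ in $L^2(S^2)$. With the moment bounds, (8) gives $\|E\psi\|=O(n^{-4})$. Thus $(P+\Pi)\psi-(\eta+\delta)\psi$ has norm $O(\delta/n)$, and it vanishes on $\Sigma_{4R}$. By (11),
$$u_\eta:=(P+\Pi)^{-1}\delta\psi=\frac{\delta}{\eta+\delta}\psi+O(n^{-1})\quad\text{in }L^2.$$
Moreover,
$$Pu_\eta=\delta\big(1-\langle u_\eta,\psi\rangle\big)\psi,\qquad1-\langle u_\eta,\psi\rangle=\frac\eta{\eta+\delta}+O(n^{-1}).$$
By Rouché's theorem the last function has a zero in the disc, and at this zero $\eta=O(\delta/n)$. This defines $\omega_m$ and $u$, with $\|u-\psi\|=O(1/n)$.

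By (2), $u$ is bounded in each $H^k$, so interpolation gives the convergence in $H^1$. Finally, (2) and (6) give $\|u\|_{H^{k+1}(\Sigma_R)}\le C_{k,R}n^{-1}\|u\|_{H^{k+1}(\Sigma_{2R})}$ for every $R\ge4M$. Iteration proves the last bound in (10). ∎

## 3 Growing modes of the linearised Einstein equations

### 3.1 The Kerr string and massive spin two

Start from ingoing Kerr coordinates $(v,r,\theta,\varphi)$ and put $dt=dv-F(r)dr$. Here $F$ is smooth, equals $1$ for $r\le2M$, equals $(r^2+a^2)/\Delta$ for $r\ge3M$, and lies between these two values elsewhere. With $\varrho^2=r^2+a^2\cos^2\theta$, the Kerr metric $g$ on $\mathbb R\times\Sigma$ is given by
$$\begin{aligned}\varrho^2g^{-1}={}&\Delta\partial_r^2+2a\,\partial_r\partial_\varphi+g_{S^2}^{-1}+2(r^2+a^2-\Delta F)\partial_t\partial_r+2a(1-F)\partial_t\partial_\varphi\\&+\big(a^2\sin^2\theta-2(r^2+a^2)F+\Delta F^2\big)\partial_t^2.\end{aligned}\tag{12}$$
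The last coefficient is negative, so the slices of constant $t$ are spacelike. The volume element is $\varrho^2dt\,dr\,d\sigma$. The *Kerr string* is the metric $G=g+dz^2$, where $z$ has period $2\pi/\mu$ and $\mu>0$ is arbitrary.

On any Ricci-flat spacetime $G$, define
$$L\gamma_{ab}=\Box\gamma_{ab}+2R_{acbd}\gamma^{cd},\qquad\beta\gamma=\operatorname{div}\gamma-\tfrac12d\operatorname{tr}\gamma.$$
We identify vectors with one-forms and write $\operatorname{Ric}'$ for the linearised Ricci tensor. The following identities are standard:
$$\begin{gathered}2\operatorname{Ric}'\gamma=-L\gamma+\mathcal L_{\beta\gamma}G,\qquad L\mathcal L_XG=\mathcal L_{\Box X}G,\qquad\beta\mathcal L_XG=\Box X,\\ \operatorname{div}L=\Box\operatorname{div},\qquad\operatorname{tr}L=\Box\operatorname{tr},\qquad \Box d=d\Box.\end{gathered}\tag{13}$$
Hence $\gamma=e^{i\mu z}h$ solves $\operatorname{Ric}'\gamma=0$ on the string whenever $h$ solves the massive spin-two equations on Kerr,
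$$(L-\mu^2)h=0,\qquad\operatorname{div}h=0,\qquad\operatorname{tr}h=0.\tag{14}$$

We call a smooth tensor field a *mode* if the Lie derivatives along $\partial_t$ and $\partial_\varphi$ act on it as $-i\omega$ and $im$. On the string we also require $\partial_z$ to act as $i\mu$.

Let $V$ be the direct sum of the complex scalars, one-forms and symmetric two-tensors on $\mathbb R^4$. We use components in the coordinates $(t,y)$, with their Euclidean norm. Let $\Box-\mu^2$ act on the first two summands and $L-\mu^2$ on the third. Apply this operator to $e^{-i\omega t}u(y)$ and multiply by $-e^{i\omega t}\varrho^2/r^2$.

The result satisfies Assumption 1. Indeed, the first three terms of (12) produce $\mathcal D$. For large $r$, the coefficient of $\partial_t^2$ is $-r^2-2Mr+O(1)$, that of $\partial_t\partial_\varphi$ is $O(1/r)$, and that of $\partial_t\partial_r$ vanishes. The Christoffel symbols are $O(r^{-2})$, with corresponding bounds on their derivatives, so they and the curvature contribute only to $B$.

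The Lie derivative along $\partial_\varphi$ has the form $\partial_\varphi+iS$. The largest eigenvalue of $S$ is $s=2$. It is simple, with eigenvector $e=\frac12(dy^1+i\,dy^2)^{\otimes2}$.

**Corollary 6.** *For large $m$ there is a mode $h=e^{-i\omega_mt}u$, with $u\in\mathscr S$, which solves (14) and satisfies (10) with $n=m-1$.*

*Proof.* Take $u$ from Theorem 5. Its scalar and one-form parts solve the equation separately and are orthogonal to $\psi$, so they vanish. By (13), the triple $(\operatorname{tr}h,\operatorname{div}h,0)$ gives another solution in the same channel and at the same frequency. It is orthogonal to $\psi$, so it vanishes too. ∎

### 3.2 The flux through the horizon

It remains to find the sign of $\operatorname{Im}\omega_m$, which is too small to be seen in (10). We write $\mathcal H=\{r=r_+\}$ for the horizon of either spacetime, and put
$$\Omega=\frac a{r_+^2+a^2},\qquad K=\partial_t+\Omega\partial_\varphi,\qquad\kappa=\frac{r_+-M}{r_+^2+a^2},\qquad\varpi=\omega_m-m\Omega.$$
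On $\mathcal H$, the Killing field $K$ is null and normal. It satisfies $\nabla_KK=\kappa K$, and $\nabla_WK$ is parallel to $K$ for every tangent vector $W$. On modes, $\mathcal L_K=-i\varpi$, and $|\varpi|\to\infty$ as $m\to\infty$. Killing's equation gives, for any one-form $X$,
$$K^a(\mathcal L_XG)_{ab}=(\mathcal L_KX)_b-2X^a\nabla_bK_a+\nabla_b\big(X(K)\big).\tag{15}$$

**Lemma 7.** *Let $\gamma=e^{i\mu z}h$, with $h$ as in Corollary 6. For large $m$ there is a one-form mode $X$ such that $\tilde\gamma=\gamma-\mathcal L_XG$ satisfies $\tilde\gamma(K,\cdot)=0$ on $\mathcal H$ and*
$$\big(2\mu+o(1)\big)\operatorname{Im}\omega_m=(r_+^2+a^2)\,(m\Omega-\operatorname{Re}\omega_m)\int_{S^2}\sum_{A,B}|\tilde\gamma_{AB}|^2\,d\sigma.\tag{16}$$
*The components are taken at $t=0$, $r=r_+$, in an orthonormal basis of $K^\perp/K$. The right-hand side is $O(m^{-\infty})$.*

*Proof.* We first fix the gauge. For large $m$, the pointwise map $\mathsf DX_b=-i\varpi X_b-2X^a\nabla_bK_a$ is invertible on $r\le3M$, and its inverse is uniformly bounded with all derivatives. Define
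$$\phi=-\frac{\gamma(K,K)}{2i\varpi+2\kappa},\qquad X^0=\mathsf D^{-1}\big(\gamma(K,\cdot)-d\phi\big),\qquad X=X^0+\big(\phi-X^0(K)\big)dt.$$
Contracting $\mathsf DX^0$ with $K$ shows that $X^0(K)=\phi$ on $\mathcal H$. Thus $X=X^0$ on $\mathcal H$, while $X(K)=\phi$ in a neighbourhood. By (15), $\tilde\gamma(K,\cdot)=0$ on $\mathcal H$. Cut $X$ off radially so that it vanishes for $r\ge3M$. By (10), it is $O(m^{-\infty})$ in every Sobolev norm.

Next we show that $\operatorname{tr}\tilde\gamma=0$ on $\mathcal H$. Perturb $G$ by the real or imaginary part of $\tilde\gamma$. The hypersurface $\mathcal H$ remains null with generator $K$, and the first variation of its expansion is $\frac12K(\operatorname{tr}\tilde\gamma)$. The background expansion and shear vanish, so the linearised Raychaudhuri equation reads $(K-\kappa)K(\operatorname{tr}\tilde\gamma)=0$. Since $\operatorname{Re}\varpi\ne0$, the trace vanishes.

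Now put
$$C^c_{ab}=\tfrac12\big(\nabla_a\tilde\gamma_b^c+\nabla_b\tilde\gamma_a^c-\nabla^c\tilde\gamma_{ab}\big),\qquad\pi=\overline{\tilde\gamma-\tfrac12(\operatorname{tr}\tilde\gamma)G}.$$
The divergence of $\pi^{ab}C^c_{ab}-\pi^{cb}C^d_{db}$ is
$$\pi^{ab}(\operatorname{Ric}'\tilde\gamma)_{ab}+\nabla_c\bar{\tilde\gamma}^{ab}\nabla_a\tilde\gamma^c_b-\tfrac12\nabla_c\bar{\tilde\gamma}^{ab}\nabla^c\tilde\gamma_{ab}-\operatorname{Re}G(d\operatorname{tr}\bar{\tilde\gamma},\operatorname{div}\tilde\gamma)+\tfrac12G(d\operatorname{tr}\bar{\tilde\gamma},d\operatorname{tr}\tilde\gamma).$$
The first term vanishes and the others are real. Hence the current
$$J^c=-2\operatorname{Im}\big(\pi^{ab}C^c_{ab}-\pi^{cb}C^d_{db}\big)$$
is conserved. It is independent of $z$ and proportional to $e^{2t\operatorname{Im}\omega_m}$. On $\mathcal H$ we have $\varrho^2\nabla r=(r_+^2+a^2)K$. Integration over $r\ge r_+$ therefore gives
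$$2\operatorname{Im}\omega_m\int J^t\varrho^2dr\,d\sigma=(r_+^2+a^2)\int_{S^2}G(J,K)\,d\sigma.$$

To evaluate the right-hand side, use
$$K_cC^c_{ab}=\nabla_{(a}\big(\tilde\gamma_{b)c}K^c\big)-\tfrac12\mathcal L_K\tilde\gamma_{ab}.$$
On $\mathcal H$ we have $\pi^{ab}K_a=0$. Contraction with $\pi^{ab}$ thus involves only tangential derivatives of $\tilde\gamma(K,\cdot)$, which vanish. It follows that
$$G(J,K)=\operatorname{Im}\big(\bar{\tilde\gamma}^{ab}\mathcal L_K\tilde\gamma_{ab}\big)=-\operatorname{Re}\varpi\sum_{A,B}|\tilde\gamma_{AB}|^2.$$

The integral on the left-hand side is a uniformly bounded quadratic form on $H^1$. By (10), we may replace the profile of $\tilde\gamma$ by $\psi$ with an error $o(1)$. The tensor $\psi$ is purely spatial and trace-free for the Minkowski metric. It is supported in $r\ge n$, and $\|\nabla\psi\|=O(1/n)$. The integral is therefore $\operatorname{Re}\omega_m\|\psi\|^2+o(1)=\mu+o(1)$. This proves (16), and (10) bounds its right-hand side. ∎

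### 3.3 Absence of real frequencies

Lemma 7 shows that $\operatorname{Im}\omega_m\ge0$. The flux controls only some components of $h$, and we need the constraints to control the rest.

**Lemma 8.** *Let $m$ be large and suppose that $\omega_m$ is real. A mode solution of (14) whose pull-back to $\mathcal H$ vanishes is zero for $r\ge r_+$.*

*Proof.* We work on Kerr near $\mathcal H$ and put $x=-g(K,K)/2\kappa$. On $\mathcal H$ we have $x=0$ and $\nabla x=K$, so $\nabla_W\nabla x=\nabla_WK$ for tangent $W$. It follows that $\Box x=2\kappa$ on $\mathcal H$ and that $g(\nabla x,\nabla x)=2\kappa x+O(x^2)$. For any tensor mode $U$ and $j\ge1$, therefore,
$$\Box(x^jU)=2jx^{j-1}\mathcal T_jU+O(x^j),\qquad\mathcal T_j=\nabla_K+j\kappa.\tag{17}$$
On modes, $\mathcal T_j$ acts pointwise as $j\kappa-i\varpi$ plus a fixed matrix built from $\nabla K$. Since $\varpi$ is real and large, every $\mathcal T_j$ is invertible.

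By hypothesis, $h=K\otimes\xi+\xi\otimes K$ on $\mathcal H$ for a one-form mode $\xi$. The trace condition gives $\xi(K)=0$ there. Write
$$h=\mathcal L_Xg+xU,\qquad X=x\xi,\qquad Y=\Box X.$$
On $\mathcal H$ we have $Y=2\mathcal T_1\xi$, $Y(K)=0$ and $\operatorname{div}X=0$. Let $W$ be tangent to $\mathcal H$. The condition $\operatorname{div}h=0$ gives $U(K,W)=-Y(W)$, and in particular $U(K,K)=0$. By (13) and (17), the wave equation on $\mathcal H$ is
$$\mathcal L_Yg-\mu^2\mathcal L_Xg+2\mathcal T_1U=0.$$
Evaluate this on $(K,W)$. By (15), the first term is $-i\varpi Y(W)$. The second term vanishes. The third is $-2i\varpi U(K,W)=2i\varpi Y(W)$. Hence $Y(W)=0$, so $Y$ is parallel to $K$. The invertible map $\mathcal T_1$ preserves the line spanned by $K$, so $\xi$ is parallel to $K$ as well.

We now have $h=c\,K\otimes K$ on $\mathcal H$, for a scalar mode $c$. Write
$$h=\nabla d\phi+xU,\qquad\phi=\tfrac12cx^2,\qquad\Box\phi=xf,$$
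with a new $U$. By (17), $f=2(2\kappa-i\varpi)c$ on $\mathcal H$. The divergence condition gives $U(K,\cdot)=-fK$ there, and the wave equation becomes
$$\nabla d(xf)-\mu^2c\,K\otimes K+2\mathcal T_1U=0.$$
Insert $K$ in one slot. The three terms give $\nabla_K(fK)$, $0$ and $-2\nabla_K(fK)$. Thus $(\kappa-i\varpi)f=0$, and $c=0$ on $\mathcal H$.

So $h$ vanishes on $\mathcal H$. If $h=x^jU$ with $j\ge1$, then (17) gives $\mathcal T_jU=0$ on $\mathcal H$, and $h$ vanishes to one order higher. Hence $h$ vanishes to infinite order, and Lemma 13 in the Appendix completes the proof. ∎

**Theorem 9.** *Let $0<a<M$ and $\mu>0$. For every sufficiently large $m$, the equations (14) have a non-zero mode solution $h$ which is smooth across the future horizon and rapidly decreasing at spatial infinity. Its frequency satisfies*
$$\operatorname{Re}\omega_m=\mu-\frac{M^2\mu^3}{2(m-1)^2}+O(m^{-4}),\qquad0<\operatorname{Im}\omega_m=O(m^{-\infty}).$$
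*In particular, $\gamma=e^{i\mu z}h$ is an exponentially growing solution of the linearised vacuum equations on the Kerr string.*

*Proof.* By Corollary 6 and Lemma 7, we only have to exclude $\operatorname{Im}\omega_m=0$. In that case (16) shows that $\gamma=\mathcal L_XG$ on pairs of vectors tangent to $\mathcal H$.

The vector $\partial_z$ is tangent to $\mathcal H$, and $\gamma(\partial_z,\cdot)=0$. Evaluating on $(\partial_z,\partial_z)$ gives $X(\partial_z)=0$ on $\mathcal H$. Evaluating on $(\partial_z,W)$ then gives $i\mu X(W)=0$ for every tangent $W$. So $X$ is a multiple of $K$ along $\mathcal H$, and the pull-back of $\mathcal L_XG$ to $\mathcal H$ vanishes. The pull-back of $h$ therefore vanishes too. By Lemma 8, $u=0$ for $r\ge r_+$, which contradicts (10). ∎

**Corollary 10.** *Let $(Z,g_Z)$ be a closed connected Ricci-flat Riemannian manifold of positive dimension. For $0<a<M$, the linearised vacuum equations on the product of Kerr with $Z$ have infinitely many growing modes which are not pure gauge.*

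*Proof.* Take $\phi\ne0$ with $-\Delta_Z\phi=\mu^2\phi$ and $\mu>0$. By (13), $\phi h$ is a solution for each $h$ in Theorem 9. Suppose that $\phi h=\mathcal L_X(g+g_Z)$ on the exterior, and split $X=X_1+X_2$ along the two factors. The components along $Z$ show that $X_2$ is a Killing field on each copy of $Z$, hence divergence-free. Taking the divergence along $Z$ of the mixed components then gives $\Delta_ZX_1=0$. So $X_1$, and with it $\phi h$, is constant along $Z$. This is a contradiction. ∎

## 4 Non-linear instability

### 4.1 The inhomogeneous linearised equations

The boundary $r=r_0$ is spacelike, and future-directed causal curves leave the spacetime through it. The same holds for metrics close to $G$. Wave equations therefore need no boundary condition there, and the standard local existence theory and energy inequalities apply [25].

For $\operatorname{Im}\zeta_0>0$ and $\nu\in\mu\mathbb Z$, let $\mathcal E(\zeta_0,\nu)$ be the space of tensor fields on the string which are finite sums
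$$e^{-i\zeta_0t+i\nu z}\sum_pt^pu_p(y),\qquad u_p\in\mathscr S.$$
Allowing powers of $t$ removes the need for any non-resonance condition.

**Lemma 11.** *If $f\in\mathcal E(\zeta_0,\nu)$ is a symmetric two-tensor with $\beta f=0$, then $f=\operatorname{Ric}'\gamma$ for some $\gamma\in\mathcal E(\zeta_0,\nu)$.*

*Proof.* Let $\hat L(\zeta)$, $\hat\Box(\zeta)$ and $\hat\beta(\zeta)$ be the operators induced on the profiles of fields $e^{-i\zeta t+i\nu z}u$, where $\Box$ acts on one-forms. Up to the factor $-\varrho^2/r^2$, the first two satisfy Assumption 1 with mass $|\nu|$. For $\operatorname{Im}\zeta>0$ we have $\nu^2-\zeta^2\notin(-\infty,0]$, so Lemma 3 applies.

The energy inequality bounds the growth rate of solutions, so both operators are injective, hence invertible, at some point high on the imaginary axis. Choose $k$ large enough for a compact connected neighbourhood of this point and $\zeta_0$ in the upper half-plane. By the analytic Fredholm theorem, the inverses are meromorphic near $\zeta_0$.

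Any element of $\mathcal E=\mathcal E(\zeta_0,\nu)$ is the residue at $\zeta_0$ of $e^{-i\zeta t+i\nu z}\hat f(\zeta)$, where $\hat f$ is a polynomial in $(\zeta-\zeta_0)^{-1}$. Replacing $\hat f$ by $\hat L(\zeta)^{-1}\hat f$ gives a preimage under $L$. The Laurent coefficients lie in $\mathscr S$, by Lemma 3 and induction. Thus $L$ maps $\mathcal E$ onto itself.

Put $D=\partial_t+i\zeta_0$, and let $N$ be the order of the pole of $\hat\Box(\zeta)^{-1}$ at $\zeta_0$. If $X\in\mathcal E$ and $\Box X=0$, then $\hat\Box\hat X$ is holomorphic. So $\hat X$ has a pole of order at most $N$, and $D^NX=0$.

We claim that $\hat\beta(\zeta_0)$ maps $\mathscr S$ onto $\mathscr S$. By (13) and Lemma 3, its range contains every element of $\mathscr S$ in the range of $\hat\Box(\zeta_0)$. The latter range is closed and of finite codimension in $H^k$. It therefore suffices to show that $\hat\beta(\zeta_0)\mathscr S$ is dense in $H^k$.

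A functional annihilating this space is a distribution on $\mathbb R^3$ supported in $\Sigma$. The transpose of $\beta$ is the Killing operator followed by an invertible algebraic map. After restoring the dependence on $t$ and $z$, the distribution thus defines a Killing field on $r>M$ which vanishes for $r<r_0$. Distributional Killing fields are smooth and are determined by their values on an open set. The functional is zero, which proves the claim.

The operator $D$ maps $\mathcal E$ onto itself and commutes with $\beta$ and $L$. If $Df_1=f$, then $D\beta f_1=0$. By the claim, we can subtract an element of $\ker D$ from $f_1$ to arrange $\beta f_1=0$. Repeating this, we write $f=D^Nf_N$ with $\beta f_N=0$. Solve $L\gamma_0=-2f_N$ in $\mathcal E$. Then $\Box\beta\gamma_0=0$, so $\gamma=D^N\gamma_0$ satisfies $\beta\gamma=0$ and $L\gamma=-2f$. By (13), $\operatorname{Ric}'\gamma=f$. ∎

### 4.2 Vacuum solutions which leave the string

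On a slice $\{t\}\times\Sigma\times S^1$, write
$$|w|_k(t)=\|r^kw\|_{H^{k+1}}+\|r^k\partial_tw\|_{H^k}.$$

**Theorem 12.** *Let $0<a<M$, $\mu>0$ and $k\ge6$. Let $\gamma$ be a mode from Theorem 9 with $m$ large, and put $\Gamma=\operatorname{Im}\omega_m$. For some $t_0$ there is a Ricci-flat Lorentzian metric $\tilde G$ on $(-\infty,t_0]\times\Sigma\times S^1$ such that*
$$|\tilde G-G-\operatorname{Re}\gamma|_k(t)=O(e^{3\Gamma t/2})\qquad(t\to-\infty).$$
*There are also $c>0$ and a point $p$ with $r(p)>3M$ with the following property. The 3-jet of $\tilde G$ at $p$ lies at distance at least $c$ from that of every metric with a non-zero parallel vector field near $p$.*

Every Kerr string has a parallel vector field, whatever its parameters and coordinates. As $T\to\infty$, the vacuum data induced by $\tilde G$ at $t=-T$ converge to those of $G$. Yet all their developments contain $p$, where they differ from the entire family of strings by a fixed amount. This is non-linear instability.

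*Proof.* We first construct a formal solution. Let $\mathcal F_j$ consist of the real fields in
$$\sum_{p+q=j}\mathcal E\big(p\omega_m-q\bar\omega_m,(p-q)\mu\big),\qquad p,q\ge0.$$
All frequencies in this sum have imaginary part $j\Gamma$, and products of fields in $\mathcal F_i$ and $\mathcal F_j$ lie in $\mathcal F_{i+j}$. Put $\gamma_1=\operatorname{Re}\gamma$. Suppose that we have found $\gamma_i\in\mathcal F_i$ for $i<j$ with
$$\operatorname{Ric}\Big(G+\sum_{i<j}\epsilon^i\gamma_i\Big)=\epsilon^jf_j+O(\epsilon^{j+1})$$
as a formal series. Then $f_j\in\mathcal F_j$, and the Bianchi identity gives $\beta f_j=0$. Applying Lemma 11 to each summand and taking the real part, we find $\gamma_j\in\mathcal F_j$ with $\operatorname{Ric}'\gamma_j=-f_j$. This continues the induction. By Taylor's theorem, $G_N=G+\sum_{j\le N}\gamma_j$ satisfies
$$\|r^k\operatorname{Ric}(G_N)\|_{H^k}=O(e^{N\Gamma t})\qquad(t\to-\infty).$$

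We next correct $G_N$ to an exact solution $\tilde G=G_N+w$. Let $\Upsilon$ be the DeTurck field, that is, the $\tilde G$-trace of the difference of the connections of $\tilde G$ and $G_N$. The reduced equation $2\operatorname{Ric}(\tilde G)=\mathcal L_\Upsilon\tilde G$ has the form
$$\tilde G^{ab}\partial_a\partial_bw=2\operatorname{Ric}(G_N)+\mathcal Q(t,y,z,w,\partial w),$$
where $\mathcal Q$ is smooth and vanishes at $(w,\partial w)=0$. For $t$ below some $t_N$, the metric $G_N$ is so close to $G$ that the relevant coefficient bounds are independent of $N$.

Solve this equation with zero data at $t=-T$. As long as $|w|_k$ stays below a fixed small constant, the energy inequality gives
$$|w|_k(t)\le C\int_{-T}^te^{C(t-t')}\|r^k\operatorname{Ric}(G_N)(t')\|_{H^k}\,dt',$$
with $C$ independent of $N$ and $T$. Choose $N\ge2$ with $N\Gamma>C$. By continuity, the solution exists up to a time $t_0$ independent of $T$ and obeys $|w|_k\le C_Ne^{N\Gamma t}$. As $T\to\infty$, a subsequence converges locally to a solution on $t\le t_0$ with the same bound.

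By the Bianchi identity, $\Box_{\tilde G}\Upsilon+\operatorname{Ric}(\tilde G)\Upsilon=0$. We may take $C$ above large enough that the energy norm of solutions of this equation grows at most like $e^{Ct}$. But the energy norm of $\Upsilon$ is $O(e^{N\Gamma t})$ as $t\to-\infty$. Hence $\Upsilon=0$, and $\tilde G$ is Ricci-flat with the stated asymptotics.

For the last claim, note that a parallel vector field $W$ satisfies
$$R_{abcd}W^d=0,\qquad W^eW^d\nabla_eR_{abcd}=0.\tag{18}$$
The 3-jets for which (18) has a solution of Euclidean length one form a closed set. It suffices to find a point where the jet of $\tilde G$ lies outside this set.

For Kerr indices put $A_{abc}=\nabla_a\gamma_{bc}-\nabla_b\gamma_{ac}$. By (10), the profile of $A_{tij}$ is $-i\omega_m\psi_{ij}+o(1)$ in $L^2$. So $A\ne0$ at some $y_0$ with $r>3M$. For very negative $t$, put $\epsilon=e^{\Gamma t}$ and choose $z$ so that $|\operatorname{Re}A|\ge c_1\epsilon$ at $p=(t,y_0,z)$, with $c_1>0$ fixed.

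The Kerr curvature is everywhere of Petrov type D, so it annihilates no non-zero vector. The first equation in (18) for $\tilde G$ therefore forces $W=\pm\partial_z+O(\epsilon)$. On the background, both the curvature and its covariant derivative vanish when any argument is $\partial_z$. Since $\gamma$ has no $z$-components, the first variation of $R_{abcz}$ is $\pm\frac12\partial_zA_{abc}$, and that of $\nabla_zR_{abcz}$ is $\mp\frac12\mu^2A_{abc}$. The second expression in (18) is thus
$$\mp\tfrac12\mu^2\operatorname{Re}A_{abc}+O(\epsilon^{3/2}),$$
which is non-zero for very negative $t$. ∎

## 5 Conclusion

We have shown that no choice of circle makes a rotating subextremal Kerr string stable. The two ingredients of the instability act far apart. The mass of the black hole binds the mode at a radius of about $m^2/M\mu^2$, and the frequencies accumulate at the threshold $\mu$ like the Coulombic eigenvalues in [1]. The rotation enters through the factor $m\Omega-\operatorname{Re}\omega_m$ in (16). Shortening the circle raises $\mu$, but this factor is still positive for large $m$. The real parts in Theorem 9 agree with the hydrogenic formula obtained for small $M\mu$ in [12].

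The growth rates we find are extremely small, and we have no quantitative lower bound for them. Our modes are also different from the much faster dipole mode computed in [13], which is not hydrogenic. The proof uses $a<M$ in Lemma 2, so the extremal string is not covered. Finally, Theorem 12 shows that solutions leave a neighbourhood of the Kerr string but does not follow them further. Their final state remains an open problem.

## Appendix: Unique continuation from the horizon

**Lemma 13.** *Let $u\in\mathscr S_m$ solve $P(\omega)u=0$ and vanish to infinite order at $r=r_+$. Then $u=0$ for $r\ge r_+$.*

*Proof.* In the channel, $\partial_r\partial_\varphi u=i(m-S)\partial_ru$ is of first order. Put
$$\xi=\log(r-r_+),\qquad\vartheta=\frac{(r-r_+)^2}{\Delta}=\frac{r-r_+}{r-r_-},\qquad\mathcal P=\partial_\xi^2+\vartheta\Delta_{S^2}.$$
Fix any $\xi_0$. For $\xi\le\xi_0+1$ we have $0<\vartheta\le1$ and $\partial_\xi\vartheta\ge c\vartheta$ for some $c>0$. The equation gives
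$$|\mathcal Pu|\le C\big(|u|+|\partial_\xi u|+\vartheta^{1/2}|\nabla_{S^2}u|\big).\tag{19}$$

Let $\chi(\xi)$ equal $1$ for $\xi\le\xi_0$ and $0$ for $\xi\ge\xi_0+1$. For $\tau\ge1$ put $w=e^{-\tau\xi}\chi u$. This function and its derivatives decay faster than any exponential as $\xi\to-\infty$. With $\mathcal A=\mathcal P+\tau^2$, we have
$$e^{-\tau\xi}\mathcal P(\chi u)=\mathcal Aw+2\tau\partial_\xi w.$$
Integration by parts in $L^2(d\xi\,d\sigma)$ gives
$$\begin{aligned}\|\mathcal Aw+2\tau\partial_\xi w\|^2&=\|\mathcal Aw\|^2+4\tau^2\|\partial_\xi w\|^2+2\tau\int(\partial_\xi\vartheta)|\nabla_{S^2}w|^2,\\ \tau^2\|w\|^2&=\langle\mathcal Aw,w\rangle+\|\partial_\xi w\|^2+\|\vartheta^{1/2}\nabla_{S^2}w\|^2.\end{aligned}$$
Together these imply
$$\tau\big(\tau^2\|w\|^2+\|\partial_\xi w\|^2+\|\vartheta^{1/2}\nabla_{S^2}w\|^2\big)\le C\|e^{-\tau\xi}\mathcal P(\chi u)\|^2.$$

For large $\tau$, the left-hand side absorbs the terms arising from (19). The commutator with $\chi$ is supported in $\xi\ge\xi_0$, so $\|w\|\le Ce^{-\tau\xi_0}$. Letting $\tau\to\infty$ shows that $u=0$ for $\xi<\xi_0$. Since $\xi_0$ was arbitrary, the lemma follows. ∎
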